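\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,fullpage}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\W}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\dx}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\tr}{tr}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\allowdisplaybreaks

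\begin{document}

\title{Hardy--Littlewood numbers with a small cofactor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hardy and Littlewood conjectured that every large non-square $N$ is a prime plus a square. We prove that
\[
N=m^2+rp,\qquad p>N^{7/8}\text{ prime},\qquad 1\le r<N^{1/8},
\]
is soluble for all non-squares $N\le X$ outside $O_\varepsilon(X^\varepsilon)$ square classes, and so for all but $O_\varepsilon(X^\varepsilon)$ squarefree $N\le X$. It is soluble for every large non-square if the Hecke $L$-functions of real quadratic fields have a common zero-free half-plane $\sigma>1-\delta$. The main step is a Type II estimate for the single polynomial $N-m^2$.
\end{abstract}
\maketitle

\section{Introduction}

Languasco and Zaccagnini \cite{LZ} studied a Ces\`aro average of the number of representations of an integer as a prime plus a square. The question behind such averages concerns individual integers: Conjecture H of Hardy and Littlewood \cite{HL} says that every large non-square has a representation. In this paper we treat one integer at a time, at the price of a small cofactor. We consider
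\begin{equation}\label{main}
N=m^2+rp,\qquad p>N^{7/8}\text{ prime},\qquad 1\le r<N^{1/8}.
\end{equation}
A large square $k^2$ has no such representation, because $k^2-m^2$ factors. Our main result is unconditional.

\begin{Theorem}\label{T1}
Let $\varepsilon>0$. The non-squares $N\le X$ for which \eqref{main} is insoluble generate only $O_\varepsilon(X^\varepsilon)$ different fields $\Q(\sqrt N)$. In particular, \eqref{main} is soluble for all but $O_\varepsilon(X^\varepsilon)$ squarefree $N\le X$.
\end{Theorem}

A large exception can only come from a zero of an $L$-function. Consider the Hecke characters $\psi$ of $\Q(\sqrt N)$ for which there are an integer $q\le N$ and a real $|\tau|\le N$ with
\[
\psi((\xi))=(\xi/\bar\xi)^{i\tau}\qquad\text{for all totally positive }\xi\equiv1\pmod q,
\]
where the bar denotes Galois conjugation. We call $N$ \emph{$\delta$-regular} if none of the functions $L(\sigma+it,\psi)$ vanishes for $\sigma>1-\delta$, $|t|\le N^3$.

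\begin{Theorem}\label{T2}
Let $0<\delta\le1/2$. If $N\ge N_0(\delta)$ is a $\delta$-regular non-square, then \eqref{main} holds for at least $N^{1/2}\exp(-(\log\log N)^5)$ values of $m$.
\end{Theorem}

Thus any common zero-free half-plane $\sigma>1-\delta$ gives \eqref{main} for every large non-square. Such a half-plane has been announced for characters of finite order \cite{Liu}, but we also need those of infinite order, so this consequence is conditional. Conjecture H itself, the case $r=1$, is not reached by our method. The exponent $7/8$ was chosen so that the sieve can be checked by hand.

Earlier work on Conjecture H averages over $N$. Davenport and Heilbronn \cite{DH} proved it for almost all $N$; for power savings see \cite{BPP,Zh,PA}. Mikawa \cite{Mi} bounded the number of exceptions by $X^{1/2+\varepsilon}$ under the Riemann hypothesis for Dirichlet $L$-functions, whose recent proof is described in \cite{Ba}. Mean square arguments stop at this exponent, even for \eqref{main}, since they count the squares among the exceptions. Grimmelt, Merikoski, Pandey and Pascadi \cite{GMPP} find primes $n^2+h\le X$ for almost all $h\le X^{2/5}$. For a single large discriminant, the estimates of Duke, Friedlander and Iwaniec \cite{DFI2} reach divisors only slightly larger than $\sqrt N$. For the fixed polynomial $n^2+1$, the Chebyshev--Hooley method gives infinitely often a prime factor above $n^{1.312}$ \cite{GM}, which is the power $0.656$ of the value.

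We use Harman's sieve \cite{Ha}, and build the cofactor $r$ so that the Type II sums can be estimated. A factorisation of $m+\sqrt N$ into two ideals is a basis of a lattice on a closed geodesic. Multiplying both ideals by many small primes gives a graph of large degree inside each lattice. By Duke's theorem this graph behaves like a random one.

Dilation by small primes goes back to Tao \cite{Ta}, Helfgott--Radziwi\l\l\ \cite{HR} and Pilatte \cite{Pi}. The long lists of primes, the comparison of shared with independent primes, and the model of random lines are taken from OpenAI's work on shifted primes \cite{OA2,OA3}; Hughes \cite{Hu} has a tensor product proof of the moment bound needed there. We use none of those results as a black box. We prove our moment bound by noting that powers of the adjacency matrix have small total influence. The dispersion in \S\ref{sI} is modelled on \cite{DFI1}, and the use of Cauchy's inequality in \S\ref{sdet} on \cite{FI}.

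\section{Settings}

From now on $N$ is a large $\delta$-regular non-square, and implied constants may depend on $\delta$. We fix a sufficiently small absolute constant $\eta>0$.

Let $K=\Q(\sqrt N)$, with discriminant $d_K$ and character $\chi_K$. Put $\OO=\Z[\sqrt N]$ and $\xi_m=m+\sqrt N$. The ideals of $\OO$ prime to $2N$ are invertible and may be identified with those of the maximal order. All our arithmetical functions are supported on them. We write $|\fa|$ for the norm, $*$ for convolution, $\bar f(\fa)=f(\bar\fa)$ and $f(\xi)=f(\xi\OO)$.

By regularity and the explicit formula, for $2\le x\le N$, $|t|\le N$ and non-trivial $\psi$ as above,
\begin{equation}\label{pnt}
\sum_{|\fp|\le x}\psi(\fp)|\fp|^{it}\ll x^{1-\delta}\log^3N,\qquad
\sum_{|\fp|\le x}1=\operatorname{li}x+O(x^{1-\delta}\log^3N).
\end{equation}
Regularity also gives $L(1,\chi_K)=(\log N)^{O(1)}$, and $L(\sigma+it,\chi_K)\ll N^{o(1)}$ for $\sigma\ge1-\delta/2$, $|t|\le N$.

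Our parameters are
\begin{gather*}
\lambda=\log\log N,\qquad s=\lfloor\lambda^3\rfloor,\qquad J=\lfloor\lambda^{40}\rfloor,\qquad z_0=N^{1/\lambda^3},\\
U=e^{\lambda^4},\qquad T=e^{\lambda^5},\qquad Y=e^{\lambda^6},\qquad y=e^{\lambda^7},\qquad P=\lfloor y/\lambda^{14}\rfloor.
\end{gather*}
We write $A\lesssim B$ for $|A|\le e^{O(\lambda^2)}B$. A quantity is \emph{negligible} if it is $O(\sqrt N e^{-c\lambda^3})$ for a constant $c>0$. An ideal is \emph{rough} if it is prime to $2N$ and all its prime factors have norm greater than $z_0$.

\subsection{The cofactor}
By \eqref{pnt}, the interval $[y,y+y/s]$ contains more than $sP$ primes that split in $K$ and do not divide $2N$. Let $\PP_1,\dots,\PP_s$ be consecutive blocks of $P$ such primes, and let $\PP$ be their union. Fix a prime ideal $\fl$ above each $\ell\in\PP$. Let $\nu_i$ take the value $(\ell+1)/P\le2\lambda^{14}$ at $\fl$ for $\ell\in\PP_i$, and vanish elsewhere. For $I\subset\{1,\dots,s\}$ let $\nu_I$ be the convolution of the $\nu_i$ with $i\in I$, and put $\nu=\nu_{\{1,\dots,s\}}$.

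Let $d_x$ be the indicator function of the prime ideals of degree one, prime to $2N$, with norm in $(x,2x]$. With $n=\lceil2\lambda\rceil$ and $z_j=z_0N^{2^{-j}/16}$ for $1\le j\le n$, define
\begin{gather*}
w_0=d_{N^{1/16-101\eta}}*(d_{z_0}*d_{z_1})*\dots*(d_{z_0}*d_{z_n}),\\
w_1=d_{N^{100\eta}}*d_Y*\nu*\bar\nu,\qquad w=w_0*w_1.
\end{gather*}
The cofactor will be counted with the weight $w$. It is supported on norms $Re^{O(\lambda)}$ for some $R=N^{1/8-\eta+o(1)}$, and $\sum w(\fa)/|\fa|\ge e^{-O(\lambda^2)}$.

Every convolution below is supported on ideals with $O(\lambda^3)$ prime factors, and is therefore bounded by $\exp(O(\lambda^3\log\lambda))\le U$.

Fix a smooth non-zero $W:\R\to[0,1]$ supported in $[1/4,1/2]$, and put $\rho(x)=W(\sqrt{1-x/N})/(2\sqrt{N-x})$ for $x<N$ and $\rho(x)=0$ otherwise. Let $\varrho(p)$ be the number of roots of $m^2\equiv N\pmod p$, and set
\[
V_1=\prod_{p\le z_0}\Bigl(1-\frac{\varrho(p)}p\Bigr),\qquad
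V_2=L(1,\chi_K)\prod_{|\fp|\le z_0}\Bigl(1-\frac1{|\fp|}\Bigr),
\]
the second product being over all primes of $K$. Both are $(\log N)^{O(1)}$. We shall compare
\[
\A(F)=\sum_mW(m/\sqrt N)F(\xi_m)\qquad\text{and}\qquad
\B(F)=\frac{V_1}{V_2}\sum_\fn F(\fn)\rho(|\fn|).
\]
Write $\RR=\A-\B$.

\subsection{Lattices}
Embed $K$ in $\R^2$ by $\xi\mapsto(\xi,\bar\xi)$, and multiply in $\R^2$ coordinatewise. For the order of discriminant $\Delta$, let $\CC_\Delta$ be the set of lattices $x\fa$ of covolume $1$, where $x\in(\R^\times)^2$ and $\fa$ is an invertible fractional ideal. This is a finite union of closed orbits of $\operatorname{diag}(e^t,e^{-t})$, which we measure by $\mathrm dt$. Put $\CC=\CC_{4N}$. The class number formula gives $|\CC|=\sqrt N(\log N)^{O(1)}$.

For $0\ne u\in\Lambda\in\CC$, let $[u]$ be the integral ideal with $\Lambda=u[u]^{-1}$. Its norm is $2\sqrt N|u_1u_2|$. Every invertible integral ideal arises from exactly one orbit of pairs $(\Lambda,u)$ with $u$ in a given quadrant. If $\fl$ is a prime of degree one and norm $\ell\nmid2N$, then
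\[
L_\ell(\Lambda)=\fl\Lambda/\ell\Lambda
\]
is a line in $\Lambda/\ell\Lambda$, and $\fl\mid[u]$ if and only if $u\in L_\ell(\Lambda)$.

Put
\[
\la u,v\ra=u_2v_1-u_1v_2,\qquad m(u,v)=\sqrt N(u_2v_1+u_1v_2).
\]
If $u_1,u_2>0$, then $v\mapsto\xi=|[u]|\,v/u$ is a bijection from $\Lambda$ to $\overline{[u]}$, and
\begin{equation}\label{xi}
\xi=m(u,v)+\la u,v\ra\sqrt N,\qquad \overline{[u]}\,[v]=\xi\OO.
\end{equation}
Fix a smooth compactly supported $G\ge0$ of integral $1$. For $u_1,u_2,\la u,v\ra>0$ let
\[
\W_0(u,v)=G\Bigl(\frac12\log\frac{u_1}{u_2}\Bigr)W\Bigl(\frac{m(u,v)}{\la u,v\ra\sqrt N}\Bigr),
\]
and let $\W_0=0$ otherwise. On its support $u_1\asymp u_2$ and $v_1\asymp-v_2\asymp\la u,v\ra/|u|$. By \eqref{xi}, for every integer $h\ge1$,
\begin{equation}\label{unfold}
\sum_mW\Bigl(\frac m{h\sqrt N}\Bigr)(f*g)(m+h\sqrt N)
=\int_\CC\sum_{\substack{u,v\in\Lambda\\ \la u,v\ra=h}}\W_0(u,v)\bar f([u])g([v])\dx\Lambda.
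\end{equation}

\section{Inserting the sieve}

Here we deduce Theorem \ref{T2} from two propositions, proved in \S\ref{sI} and \S\ref{sII}. For a function $\kappa$ on $(0,\infty)$, let $\kappa^\flat(\fb)=\kappa(|\fb|)$ if $\fb$ is rough, and $\kappa^\flat(\fb)=0$ otherwise.

\begin{Proposition}\label{PI}
Let $0\le\gamma_0\lesssim1$ be supported on rough ideals, and suppose that $\gamma=\gamma_0*w_1$ is supported on norms at most $N^{1/2+3\eta}$. Let $0\le\kappa\lesssim1$ be smooth, with $(x\frac{\mathrm d}{\mathrm dx})^j\kappa\ll_jY^{j+1}$. Then $\RR(\gamma*\kappa^\flat)$ is negligible.
\end{Proposition}

\begin{Proposition}\label{PII}
Let $\alpha,\beta$ be bounded by $1$ and supported on rough ideals of norm at most $N^{1/2-\eta}$. Then $\RR(\alpha*\beta*w)$ is negligible.
\end{Proposition}

In $\RR(F*w)$ only the values $F(\fn)$ with $|\fn|=N^{7/8+\eta+o(1)}$ matter. Put $z=N^{1/8-4\eta}$ and $Z=N^{3/8+3\eta}$. Proposition \ref{PII} applies to factorisations $\fn=\fa\fb$ with $Z<|\fa|\le Zz$. It allows a bounded number of inequalities between quantities depending on $\fa$ and on $\fb$, since Perron's formula separates each at the cost of a logarithm \cite[Chapter 3]{Ha}.

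Let $e_z$ be the indicator of the rough ideals with no prime factor of norm below $z$. Put
\[
\Theta_1(\fn)=e_z(\fn)\bigl(1-\#\{\fp\mid\fn:|\fp|\le Z\}\bigr).
\]
Let $\Theta(\fn)=0$ if $\fn$ has a divisor with norm in $(Z,Zz]$, and $\Theta(\fn)=\Theta_1(\fn)$ otherwise. A composite $\fn$ has a prime factor of norm at most $Zz$. Hence $\Theta\le\one_{\rm prime}$ in our range.

We claim that $\RR(\Theta*w)$ is negligible. Order the prime ideals by norm, breaking ties arbitrarily. Iterating Buchstab's identity gives, for rough $\fn$ and $Z'\ge1$,
\[
e_z(\fn)=\sum_{\substack{\fd\mid\fn\\|\fd|\le Z'}}\mu(\fd)
+\sum_{\substack{\fd\mid\fn\\Z'<|\fd|\le Z'|\fp(\fd)|}}\mu(\fd)\,
\one[\text{no prime of $\fn/\fd$ precedes $\fp(\fd)$}].
\]
Here $\fd$ is composed of primes of norm below $z$, and $\fp(\fd)$ is the first of them. Apply this to $\fn$ with $Z'=Z$, and to $\fn/\fp$ with $Z'=Z/|\fp|$ for $z\le|\fp|\le Z$. The first sums are covered by Proposition \ref{PI} with $\kappa=1$, and the second by Proposition \ref{PII}. This deals with $\Theta_1$.

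The function $\Theta_1-\Theta$ is supported on products of at most seven primes. We list these in order and take for $\fa$ the first subproduct with norm in $(Z,Zz]$. Proposition \ref{PII} applies again, and the claim follows.

Now use \eqref{pnt} with the variables $x_i=8\log|\fp_i|/\log N$. We get
\[
\frac{\B(\Theta*w)}{\B(\one_{\rm prime}*w)}
=1-\sum_{k=2}^6\frac7{k!}\int\frac{c(x)-1}{x_1\cdots x_k}\dx x_1\cdots\mathrm dx_{k-1}+O(\eta)+o(1).
\]
The integral is over $x_i\ge1$ with $\sum x_i=7$ and no subsum in $(3,4]$, and $c(x)=\#\{i:x_i\le3\}$. The term $k=2$ vanishes. The others are bounded as follows; the minimum of $x_1\cdots x_k$ on a polytope is attained at a vertex.
\[
\begin{array}{l|c|c|c|c}
&c(x)-1&\text{volume}\le&x_1\cdots x_k\ge&\text{contribution}\le\\ \hline
k=3,\ \max x_i\le3&2&2&9&14/27\\
k=3,\ \max x_i>4&1&3/2&5&7/20\\
k=4&3&1/3&6&7/144\\
k=5&4&2/3&3&7/135\\
k=6&5&1/120&2&1/1000
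\end{array}
\]
For $k=5,6$ we used the whole simplex. For $k=4$, all $x_i\le3$, and each of the three splittings into pairs has a pair with sum at most $3$. Outside a null set these three pairs have no common element. The region therefore consists of four copies of the tetrahedron with vertices $(2,1,1,3)$, $(1,2,1,3)$, $(1,1,2,3)$, $(\frac32,\frac32,\frac32,\frac52)$, whose volume is $1/12$.

The last column adds up to less than $0.98$. So, for small $\eta$,
\[
\A(\one_{\rm prime}*w)\ge\A(\Theta*w)\ge\sqrt N\,e^{-O(\lambda^2)}.
\]
Each $m$ has weight at most $U$. A prime ideal that divides $\xi_m$ and is prime to $2N$ has degree one. Taking norms, we obtain Theorem \ref{T2}.

\section{Evaluation of the Type I sums}\label{sI}

We prove Proposition \ref{PI}, using Lemma \ref{duke} below. Put $X_\fq=\int\kappa(b)\rho(b|\fq|)\dx b$, so that $\sum\gamma(\fq)X_\fq\lesssim\sqrt N$. We show that both $\A(\gamma*\kappa^\flat)$ and $\B(\gamma*\kappa^\flat)$ equal $V_1\sum\gamma(\fq)X_\fq$ up to a negligible error.

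The $O(\lambda^3)$ primes of norm greater than $z_0$ that divide $2N$ affect either sum by $O(U^2\sqrt N/z_0)$, and we ignore them. We remove the smaller primes with the fundamental lemma \cite[Lemma 6.3]{IK} at level $N^\eta$. Its relative error is $O(e^{-\eta\lambda^3})$.

\subsection{Evaluation of $\B$}
For $|\fd|\le N^\eta$, Mellin inversion and a shift to the line $\sigma=1-\delta/2$ give
\[
\sum_{\fd\mid\fb}\kappa(|\fb|)\rho(|\fb\fq|)=\frac{L(1,\chi_K)X_\fq}{|\fd|}+O\Bigl(\frac{N^{1/2-\delta/5}}{|\fq\fd|}\Bigr),
\]
where $\fb$ runs over all ideals of $K$. The sieve now gives the required formula.

\subsection{Evaluation of $\A$}
Write $\fq=\fa\fp$, where $\fp$ is the prime counted by $d_{N^{100\eta}}$. If a rational prime divides $\fa$, then $\fq$ divides no $\xi_m$. Such $\fa$ contribute $\lesssim\sqrt N/P$ to the main term, and we discard them.

For the other $\fa$ we sieve the integers $(N-m^2)/|\fq|$ by the rational primes $p\le z_0$. The density is $\varrho(p)/p$, except that it is $1/p$ at the at most $2s+1$ sieving primes dividing $|\fa|$. These primes exceed $Y$, so the sieve product is $V_1(1+O(s/Y))$.

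It remains to bound the remainder. For a sieve divisor $d$, the conditions $\fa\mid\xi_m$ and $d|\fa|\mid N-m^2$ define classes $m\equiv m_0\pmod a$, where
\[
a=d|\fa|\le N^{1/2-96\eta},\qquad m_0^2\equiv N\pmod a.
\]
Put $\fc=a\Z+\xi_{m_0}\Z$. Each $\fc$ occurs with total coefficient $N^{o(1)}$. We separate the variables in $\kappa((N-m^2)/|\fq|)$ by Mellin inversion, at a cost $N^{o(1)}$. This replaces $W$ by $W_t(x)=W(x)(1-x^2)^{it}$ with $|t|\le N^\eta$. The remainder attached to $\fc$ and $\fp$ is then
\[
\Xi_\fp(\fc)=\sum_{m\equiv m_0\ (a)}W_t(m/\sqrt N)\Bigl(\one[\xi_m\in\fp\fc]-\frac1{|\fp|+1}\Bigr),
\]
up to an acceptable error $O(N^\eta/|\fp|+\sqrt N/(a|\fp|^2))$. It suffices to prove that
\begin{equation}\label{disp}
\sum_{\fc:\,A<a\le2A}\Bigl|\sum_\fp\beta_\fp\Xi_\fp(\fc)\Bigr|\ll N^{1/2-\eta+o(1)}\qquad(|\beta_\fp|\le1).
\end{equation}

Comparing sums with integrals gives $\Xi_\fp(\fc)\ll N^\eta+\sqrt N/(a|\fp|^2)$, unless $|\fp|$ divides $a$. That happens for $O(1)$ primes, for which $\Xi_\fp(\fc)\ll1+\sqrt N/(a|\fp|)$. This proves \eqref{disp} for $A\le N^{1/2-102\eta}$.

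For larger $A$ we have $\Xi_\fp(\fc)\ll N^{2\eta}$. The form $(a,2m_0,(m_0^2-N)/a)$ has content $e\mid d$. Thus $\fc$ corresponds to an orbit of pairs $(\Lambda,u)$ with $\Lambda\in\CC_{4N/e^2}$, $u$ primitive, $u_1,u_2>0$ and $a=2\sqrt Nu_1u_2$. As in \eqref{xi}, the integers $m\equiv m_0\pmod a$ are the numbers $m(u,v)$ with $\la u,v\ra=1$, and $\xi_m\in\fp\fc$ means $v\in\fp\Lambda$.

Apply Cauchy's inequality in $\fc$, and extend the sum to all such pairs with $e\le N^\eta$, using a smooth cutoff in $u$. The terms with $|\fp|=|\fp'|$ contribute $AN^{104\eta+o(1)}$.

For $|\fp|\ne|\fp'|$ we must integrate over $\CC_{4N/e^2}$ a smooth function of $\Lambda$ and of two lines. Its mean over independent lines is zero, because a primitive vector lies on a random line modulo $p$ with probability $1/(p+1)$. Lemma \ref{duke} applies with $q,Q\le N^{O(\eta)}$, so these terms contribute $N^{1/2-\delta_0+O(\eta)}$ in all. The left side of \eqref{disp} is therefore
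\[
\ll AN^{52\eta+o(1)}+N^{1/2-\delta_0/2+O(\eta)},
\]
which is enough for small $\eta$.

\section{Evaluation of the Type II sums and conclusion of the proofs}\label{sII}

This section relies on two estimates, \eqref{alt} and \eqref{free}, whose proofs are postponed.

\subsection{Proof of Proposition \ref{PII}}
We may assume that $\alpha,\beta\ge0$, that they are supported on norms in $(A,2A]$ and $(B,2B]$ with $A\ge B$, and that $ABR=Ne^{O(\lambda)}$. Then
\[
N^{\eta/2}\le\sqrt N/(y^sA)\le N^{1/16}.
\]
Using a binary expansion, choose one factor from each pair $d_{z_0}*d_{z_j}$ so that the convolution $f$ of $\alpha$ with the chosen factors is supported on norms $\sqrt Ny^{-s}e^{O(\lambda)}$. Let $g$ be the convolution of $\beta$ with $d_{N^{100\eta}}$ and the rest of $w_0$. Then
\[
\alpha*\beta*w=f*g*d_Y*\nu*\bar\nu.
\]
The functions $f,g$ are supported on rough ideals, and $g*d_Y$ is also supported on norms $\sqrt Ny^{-s}e^{O(\lambda)}$. Only $O(\lambda)$ primes have been attached, so $f,g\lesssim1$.

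Let $(\chi_j)$ be a smooth partition of unity on $(0,\infty)$, each member supported on an interval of relative length $O(1/Y)$. Let $c_j\lesssim1$ be the mean of $f$ over rough ideals with weight $\chi_j(|\fa|)$. Put $\kappa=\sum c_j\chi_j$ and $f_0=f-\kappa^\flat$. The contribution of $\kappa^\flat$ to $\RR$ is negligible by Proposition \ref{PI}.

The function $f_0\lesssim1$ is a sum of pieces with sum zero on short intervals. Hence, for differentiable $F$,
\begin{equation}\label{bal}
\sum_\fa f_0(\fa)F(|\fa|)\lesssim\frac{\sqrt N}{y^sY}\sup_x|xF'(x)|.
\end{equation}
In particular $f_0$ contributes $\lesssim\sqrt N/Y$ to $\B$. Its contribution to $\A$ is the sum $S_\emptyset$, where for $I\subset\{1,\dots,s\}$ we put
\[
S_I=\E_h\sum_mW\Bigl(\frac m{h\sqrt N}\Bigr)(f_0*g*d_Y*\nu*\bar\nu*\nu_I*\bar\nu_I)(m+h\sqrt N).
\]
Here $h=\prod_{i\in I}\ell_i$, with independent uniform $\ell_i\in\PP_i$. Let $\mu_i\ge y$ be the mean of $\ell+1$ on $\PP_i$. We prove in \S\S\ref{sgraph}--\ref{snorm} that
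\begin{equation}\label{alt}
\sum_I(-1)^{|I|}S_I\prod_{i\in I}\mu_i^{-1}\quad\text{is negligible},
\end{equation}
and in \S\ref{sdet} that
\begin{equation}\label{free}
S_I\ll y^{|I|}\sqrt N/U\qquad(I\ne\emptyset).
\end{equation}
So $S_\emptyset$ is negligible. This proves Proposition \ref{PII}, and with it Theorem \ref{T2}.

\subsection{Proof of Theorem \ref{T1}}
Let $\delta<1/8$, and suppose that $N\le X$ fails to be $\delta$-regular because of a character $\psi$. If $\psi$ were Galois invariant, its $L$-function would be a product of two Dirichlet $L$-functions, contrary to Lemma \ref{zeros}(i).

Hence $\psi$ induces a cuspidal representation $\pi$ of $GL_2/\Q$ with the same $L$-function and with analytic conductor $X^{O(1)}$. By Lemma \ref{zeros}(ii) there are $O(X^\varepsilon)$ such $\pi$, if $\delta$ is small in terms of $\varepsilon$. We have $\pi\simeq\pi\otimes\chi_K$, and a cuspidal $\pi$ has at most three non-trivial self-twists. So $O(X^\varepsilon)$ fields occur. Theorem \ref{T2} covers all other $N\ge N_0(\delta)$.

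\section{Lemmas}

We recall two elementary facts. A disc of area $A$ centred at the origin contains $O(1+A/V)$ primitive vectors of a lattice of covolume $V$.

A function $\phi$ on a finite product probability space, with values in a Hilbert space, has the orthogonal Hoeffding decomposition $\phi=\sum_S\phi_S$. Here $\phi_S$ depends only on the coordinates in $S$ and has mean zero in each of them. The \emph{total influence} is
\[
\Inf(\phi)=\sum_S|S|\,\E\|\phi_S\|^2=\frac12\sum_\ell\E\|\phi(L)-\phi(L^\ell)\|^2,
\]
where $L^\ell$ is $L$ with the coordinate $\ell$ resampled.

\begin{Lemma}[Duke's theorem with level]\label{duke}
There are absolute constants $\delta_0,C>0$ with the following property. Let $\Delta>0$ be a non-square discriminant. Let $q$ be a squarefree product of split primes not dividing $\Delta$, with a prime ideal chosen above each. Let $F(\Lambda,L)$ be a smooth function of a lattice $\Lambda$ of covolume $1$ and of lines $L=(L_\ell)_{\ell\mid q}$ in the spaces $\Lambda/\ell\Lambda$. Suppose that, for some $Q\ge1$, its derivatives of order at most $C$ are bounded by $Q$, and that it vanishes when $\Lambda$ has a non-zero vector shorter than $1/Q$. Then
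\[
\frac1{|\CC_\Delta|}\int_{\CC_\Delta}F(\Lambda,L(\Lambda))\dx\Lambda=\E_\Lambda\E_LF(\Lambda,L)+O\bigl((qQ)^C\Delta^{-\delta_0}\bigr).
\]
On the right, $\Lambda$ has Haar distribution and the lines are independent and uniform.
\end{Lemma}

This is the standard quantitative adelic form of \cite{Du}. The left side is an average over a homogeneous toral set of discriminant $\Delta$, projected to $\Gamma_0(q)\backslash SL_2(\R)$; see \cite[Theorem 4.6]{ELMV} and \cite[\S7]{Ve}. The rate comes from the formulae of Waldspurger and Hecke, the local bounds of \cite{CU} and the subconvex bounds of \cite{MV}, which are polynomial in the level and in the spectral parameter.

\begin{Lemma}\label{zeros}
\textup{(i)} \textup{(\cite{OA1}; see also \cite{Ba})} No Dirichlet $L$-function vanishes for $\sigma>7/8$.

\textup{(ii)} \textup{(\cite{BTZ,HT})} Consider the cuspidal representations of $GL_2/\Q$ with central character of finite order and analytic conductor at most $Q$. Their $L$-functions have in total $O_\varepsilon(Q^{C\delta+\varepsilon})$ zeros with $\sigma>1-\delta$, $|t|\le Q$, where $C$ is absolute.
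\end{Lemma}

The next lemma extends Lemma \ref{duke} to conditions that involve all the primes of $\PP$.

\begin{Lemma}\label{transfer}
Let $k\le\lambda^{O(1)}$ and $Q\le\exp(\lambda^{O(1)})$. Let $F(\Lambda,L)$ be a sum of at most $Q$ expressions
\[
\pm\sum_{u_1,\dots,u_k}V(u_1,\dots,u_k)\prod_{i=1}^k\one\bigl[\{\ell\in\PP:u_i\in L_\ell\}=D_i\bigr],\qquad |D_i|\le sJ.
\]
Here $(u_i)$ runs over a family of tuples of primitive vectors that is preserved by isomorphisms of oriented lattices. The function $V\ge0$ is smooth, is supported on $1\le|u_i|\le Q$, and has derivatives of order at most $C$ bounded by $Q$. Then, for every fixed $B$,
\[
\frac1{|\CC|}\int_\CC F(\Lambda,L(\Lambda))\dx\Lambda=\E_\Lambda\E_LF+O(\exp(-\lambda^B)).
\]
\end{Lemma}

\begin{proof}
For $\ell\notin\bigcup D_i$ the condition is that $L_\ell$ contains no $u_i$. Expand these conditions by inclusion--exclusion up to order $b=\lceil\lambda^{B'}\rceil$. By Bonferroni's inequalities, the error is at most the sum of the terms of order $b$. There are $N^{o(1)}$ terms, each of level $N^{o(1)}$, so Lemma \ref{duke} applies to all of them, including those in the error. For independent lines the error is at most
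\[
Q^{O(k)}\frac1{b!}\Bigl(\sum_{\ell\in\PP}\frac k\ell\Bigr)^b\le Q^{O(k)}\frac{k^b}{b!},
\]
which is small enough for large $B'$.
\end{proof}

\section{Passage to the dilation graph}\label{sgraph}

In this section we reduce \eqref{alt} to a statement about a random matrix. The cancellation \eqref{bal} is not used.

\subsection{The graph}
A \emph{list} is an element $D$ of $\prod_i\PP_i^J$; it has $s$ groups of $J$ slots. Put $\pi_D=\prod_{\ell\in D}(\ell+1)$, and let $\fd_D$ be the product of the corresponding ideals $\fl$. Let $H=(2y)^{sJ}$.

Fix a lattice $\Lambda$ and lines $L=(L_\ell)_{\ell\in\PP}$. A \emph{vertex} is a pair $x=(D,u)$ with $u\in\Lambda$ primitive and $|u|\le H$. It is \emph{active} if the entries of $D$ are distinct and are exactly the primes $\ell\in\PP$ with $u\in L_\ell$. Put $A_x=\pi_D$ if $x$ is active, and $A_x=0$ otherwise. Real functions on the vertices carry the inner product $(\Phi,\Phi')=\E_D\sum_u\Phi_{(D,u)}\Phi'_{(D,u)}$.

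For $I\subset\{1,\dots,s\}$, a random \emph{$I$-move} is made as follows, all choices being uniform.
\begin{itemize}
\item In each group choose two distinct slots, the \emph{exchange slot} and the \emph{test slot}. All exchange slots, and the test slots of the groups in $I$, are \emph{free}. The other slots are \emph{shared}.
\item Form lists $D,D'$ by placing one common prime in each shared slot and two independent primes in each free slot.
\item For each $i\in I$ draw a further prime $\ell_i\in\PP_i$. Let $h$ be the product of the shared primes and of these $\ell_i$.
\end{itemize}
Write $\E_I$ for the expectation, and $\pi$ for the product of $\ell+1$ over the shared primes.

An \emph{edge} from $x=(D,u)$ to $x'=(D',v)$ is a move together with primitive $u,v$ satisfying $\la u,v\ra=h$. Its weight $\W(u,v)$ is $\W_0(u,v)$ times a smooth cutoff that equals $1$ for $|\log(u_1u_2/h)|\le\lambda^2$ and vanishes for $|\log(u_1u_2/h)|\ge2\lambda^2$. On the support, $|u|$ and $|v|$ are within a factor $O(e^{\lambda^2})$ of $\sqrt h$. Therefore
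\begin{equation}\label{deg}
\text{given $h$ and one of $u,v$, there are $\lesssim1$ choices for the other.}
\end{equation}

An edge is \emph{good} if it satisfies the following conditions.
\begin{enumerate}
\item[(a)] All the primes drawn in the move are distinct.
\item[(b)] If $I=\emptyset$, no free prime of $D'$ divides $\la v,\tilde v\ra$ for any primitive $\tilde v\ne v$ such that $|\la v,\tilde v\ra|\le e^{3\lambda^2}h$ and $\la u,\tilde v\ra$ is the product of the entries of $D$ with one slot omitted from each group. The corresponding condition holds with the two ends interchanged.
\end{enumerate}
In (b) there are $\lesssim J^s$ vectors $\tilde v$. Each $\la v,\tilde v\ra$ is non-zero and has $O(sJ)$ prime factors in $\PP$. So, given $D,u,v$ and the slots, the first half of (b) fails with probability at most $U/P$. The second half is symmetric.

Define the matrix $M=M(\Lambda,L)$ by
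\[
(\Phi,M\Phi')=\sum_I(-1)^{|I|}\,\E_I\sum_{\substack{\la u,v\ra=h\\ \text{good}}}\W(u,v)\frac{\sqrt{A_xA_{x'}}}{\pi}\,\Phi_x\Phi'_{x'}.
\]

\begin{Proposition}\label{PM}
Let $k=\lceil\log H\rceil$. For every $\Lambda$ of covolume $1$ and independent uniform lines,
\[
\E_L\tr(M^*M)^k\le0.9^{2sk}.
\]
\end{Proposition}

\subsection{Proof of \eqref{alt}}
For $\Lambda\in\CC$ take $L=L(\Lambda)$ and
\[
\Phi_{(D,u)}=\sqrt{A_{(D,u)}}\,\bar f_0([u]\fd_D^{-1}),\qquad
\Phi'_{(D,u)}=\sqrt{A_{(D,u)}}\,(g*d_Y)([u]\fd_D^{-1}).
\]
Put $\Pi=\prod_i\mu_i^{J-1}$. Each ideal that occurs accounts for a set of pairs $(\Lambda,u)$ of measure $O(\log H)$. Hence
\[
\int_\CC\|\Phi\|^2\dx\Lambda\lesssim(\E_D\pi_D)\sum_\fa f_0(\fa)^2\lesssim\Pi\sqrt N,
\]
and the same bound holds for $\Phi'$.

Expanded over closed walks, $\tr(M^*M)^k$ has the form required in Lemma \ref{transfer}. By that lemma and Proposition \ref{PM}, we have $\|M\|\le0.95^s$ outside a subset of $\CC$ of measure at most $|\CC|H^{-s/10}$. On that subset we use $(\Phi,M\Phi')\ll H^{O(1)}$. Thus
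\begin{equation}\label{global}
\int_\CC(\Phi,M\Phi')\dx\Lambda\lesssim0.95^s\,\Pi\sqrt N.
\end{equation}

We now identify the left side. First restore the edges that satisfy (a) but not (b). For these $\E_L(A_xA_{x'}/\pi)\le1$. By Lemma \ref{transfer}, \eqref{deg} and the probability estimate for (b), they contribute $\lesssim|\CC|(U/P)\E_\emptyset h\lesssim\Pi\sqrt NU/P$.

Next apply \eqref{unfold}. The functions $f_0$ and $g*d_Y$ are supported on ideals prime to $\PP$, so the vertices concerned are automatically active. The extra cutoff in $\W$ equals $1$ on them. If $d$ is the product of the shared primes, then $d$ divides $\overline{[u]}[v]$. The element \eqref{xi} is therefore $d\xi$, where $\xi=m+h_I\sqrt N\in\OO$ and $h_I=\prod_{i\in I}\ell_i$. Moreover $A_xA_{x'}/\pi$ equals $\pi$ times the product of $\ell+1$ over the free primes of both lists. If we drop (a) from the resulting sum, the term belonging to $I$ becomes exactly
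\[
(-1)^{|I|}(\E_I\pi)S_I=(-1)^{|I|}\,\Pi S_I\prod_{i\in I}\mu_i^{-1}.
\]

A term violating (a) has one of three properties: $dh_I$ is not squarefree; or $\xi$ is not prime to $dh_I$; or $\xi$ is divisible by some $\fl^2$ or $\bar\fl^2$. (A free prime common to both lists divides $\xi$, hence $h_I$.) With the shared primes weighted by $\pi$, these occur for a proportion $O(\lambda^{O(1)}/P)$ of the triples $(d,h_I,m)$. The convolution is at most $U$, so the total error is $O(U^2\Pi\sqrt N/P)$. Dividing \eqref{global} by $\Pi$ gives \eqref{alt}.

\section{The norm of the random graph}\label{snorm}

No arithmetic is needed in this section. We fix $\Lambda$ and prove Proposition \ref{PM}.

Let $\Phi,\Phi'$ be vectors depending arbitrarily on $L$ and vanishing at inactive vertices. Put $\|\Phi\|_+^2=\E_L\|\Phi\|^2+\Inf(\Phi)$. The main point is the inequality
\begin{equation}\label{key}
\E_L(\Phi,M\Phi')\lesssim0.86^s\,\|\Phi\|_+\|\Phi'\|_+.
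\end{equation}

\subsection{Removing the conditioning}
For $x=(D,u)$, let $\sigma_x$ replace $L_\ell$ by the line through $u$ for every $\ell\in D$. Put $\phi_x=\pi_D^{-1/2}\Phi_x\circ\sigma_x$, and define $\phi'_{x'}$ in the same way. Then $\phi_x$ does not depend on the lines indexed by $D$, and
\[
\E_L\phi_x^2=\E_L\Phi_x^2,\qquad \Inf(\phi_x)\le\Inf(\Phi_x).
\]
On a good edge, $u$ and $v$ span the same line modulo each shared prime, since that prime divides $h$. Hence
\begin{equation}\label{cond}
\E_L\frac{\sqrt{A_xA_{x'}}}\pi\Phi_x\Phi'_{x'}=\E_L\,(\phi_x\circ\sigma_{x'})(\phi'_{x'}\circ\sigma_x).
\end{equation}

We wish to replace the right side by $\E_L\phi_x\phi'_{x'}$. Both products are supported on the event $\Omega$ that $u,v\notin L_\ell$ for all $\ell\notin D\cup D'$. We claim that, for each $I$,
\begin{equation}\label{infl}
\E_I\sum_{\text{good}}\W(u,v)\,\E_L\one_\Omega|\phi_x\circ\sigma_{x'}-\phi_x|^2\le\lambda^{-10s}\Inf(\Phi).
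\end{equation}

Let $p_1,\dots,p_b$, with $b\le2s$, be the free primes of $D'$. Let $\sigma^{(i)}$ set the lines at $p_i,\dots,p_b$ to pass through $v$. We telescope from $\phi_x\circ\sigma^{(1)}=\phi_x\circ\sigma_{x'}$ to $\phi_x\circ\sigma^{(b+1)}=\phi_x$ and use Cauchy's inequality. Let $G_{x,\ell}(L)$ be the mean of $|\phi_x(L)-\phi_x(L^\ell)|^2$ over the resampled line. The $i$th difference satisfies
\[
\E_L\one_\Omega|\phi_x\circ\sigma^{(i)}-\phi_x\circ\sigma^{(i+1)}|^2
=\E_L\Bigl(\one_\Omega\,G_{x,p_i}\prod_{j\ge i}(p_j+1)\one[v\in L_{p_j}]\Bigr).
\]

Now average over $p_1,\dots,p_b$. Given $L,D,v$ and $p_1,\dots,p_i$, the event $\Omega$ forces
\[
\{p_{i+1},\dots,p_b\}=\{\ell\notin D\cup\{p_1,\dots,p_i\}:v\in L_\ell\}.
\]
So at most $2^s$ tuples $(p_j)_{j>i}$ contribute. Each $j\ge i$ carries a factor $(p_j+1)/P\le2\lambda^{14}$, and the average over $p_1,\dots,p_{i-1}$ costs nothing. The left side of \eqref{infl} is therefore at most
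\[
\lambda^{29s}\,\E_D\sum_u\sum_{\ell\notin D}\E_L\bigl(G_{x,\ell}\cdot n(x,\ell,L_\ell)\bigr).
\]
Here $n(x,\ell,L_\ell)$ is the mean, over the slots and $h$, of the number of $v\in L_\ell$ that occur in a good edge from $x$ of non-zero weight with $\ell$ free in $D'$.

If $I=\emptyset$, condition (b) allows at most one such $v$ on a given line. This $v$ determines $h$, and $h$ determines the exchange slots. Thus $n\le J^{-s}$.

If $I\ne\emptyset$, write $h=h_0\ell_i$ for one $i\in I$ and fix $h_0$, which is prime to $\ell$ by (a). The vectors $v$ are primitive, lie in a disc of area $\lesssim h_0y$, and belong to the sublattice
\[
\{v\in\Lambda:h_0\mid\la u,v\ra,\ v\in L_\ell\}
\]
of index $h_0\ell$. There are $\lesssim1$ of them, and each determines $\ell_i$. Thus $n\lesssim1/P$, and again $n\le J^{-s}$.

Since $\sum_\ell\E_LG_{x,\ell}=2\Inf(\phi_x)$, we obtain \eqref{infl}. The same estimate holds at the other end of the edge. By Cauchy's inequality and \eqref{deg}, replacing \eqref{cond} by $\E_L\phi_x\phi'_{x'}$ costs $\lesssim2^s\lambda^{-5s}\|\Phi\|_+\|\Phi'\|_+$.

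We then restore the edges that are not good. Note that $\phi_x=0$ if $D$ has a repeated entry. From any other vertex, the edges violating (a), or the relevant half of (b), have total weight $\lesssim U/P$. By Cauchy's inequality and \eqref{deg}, restoring them costs $\lesssim2^s(U/P)^{1/2}\|\Phi\|_+\|\Phi'\|_+$.

\subsection{The alternating sum}
Fix $L$, and regard $\phi,\phi'$ as functions of the list with values in $\ell^2$ of the primitive vectors. By \eqref{deg}, the matrix $T_h=(\W(u,v)\one[\la u,v\ra=h])$ has norm $\lesssim1$. To finish the proof of \eqref{key} it is enough to show that
\begin{equation}\label{ann}
\sum_I(-1)^{|I|}\,\E_I\bigl(\phi(D),T_h\phi'(D')\bigr)\lesssim0.86^s\|\phi\|\|\phi'\|.
\end{equation}

Fix the slots. As $h$ does not involve the exchange slots, we may average $\phi$ and $\phi'$ over their entries. Let $\phi_S,\phi'_S$, for $S\subset\{1,\dots,s\}$, be the Hoeffding components of these averages with respect to the $s$ test slots. The $I$-move retains the pairs $(S,S')$ with $I\cap(S\cup S')=\emptyset$, and the value of a retained pair does not depend on $I$. The alternating sum thus retains exactly the pairs with $S\cup S'=\{1,\dots,s\}$. It is
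\[
\lesssim\sum_{S\cup S'=\{1,\dots,s\}}\|\phi_S\|\|\phi'_{S'}\|
\le\Bigl(\frac{1+\sqrt{17}}8\Bigr)^s
\Bigl(\sum_S4^{|S|}\|\phi_S\|^2\Bigr)^{1/2}\Bigl(\sum_S4^{|S|}\|\phi'_S\|^2\Bigr)^{1/2},
\]
because $(1+\sqrt{17})/8$ is the norm of $\left(\begin{smallmatrix}0&1/2\\1/2&1/4\end{smallmatrix}\right)$.

Now average over the slots, using the Hoeffding decomposition with respect to all $sJ$ slots. Consider a component that involves a proportion $t_i$ of the $i$th group. It survives only if it avoids every exchange slot, and it gains a factor $4$ for each test slot it meets. Its squared norm is therefore counted with mean weight
\[
\prod_{i=1}^s(1-t_i)\Bigl(1+\frac{3t_iJ}{J-1}\Bigr)\le\Bigl(\frac43\cdot\frac J{J-1}\Bigr)^s.
\]
Since $\frac43\cdot\frac{1+\sqrt{17}}8<0.854$, this proves \eqref{ann}, and hence \eqref{key}.

\subsection{Moments}
Let $\widetilde M=\left(\begin{smallmatrix}0&M\\M^*&0\end{smallmatrix}\right)$ and $m_j=\E_L\tr\widetilde M^{2j}$. We use the Hilbert--Schmidt norm on matrices.

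Each entry of $\widetilde M^j$ is a linear combination of products $\prod_\ell\chi_\ell(L_\ell)$ of indicator functions, with coefficients of total size $H^{O(j)}$. If $\chi_\ell$ has mean $t_\ell$, such a product $\chi$ satisfies
\[
\sum_S2^{|S|}\,\E_L\chi_S^2=\prod_\ell\bigl(t_\ell^2+2t_\ell(1-t_\ell)\bigr)\le1.
\]
Hence $\sum_S2^{|S|}\E_L\|(\widetilde M^j)_S\|^2\le H^{O(j)}$, and Jensen's inequality gives
\begin{equation}\label{jensen}
\Inf(\widetilde M^j)\le m_j\log_2\bigl(H^{O(j)}/m_j\bigr).
\end{equation}

Suppose that $m_k>0.9^{2sk}$. The sequence $m_j$ is log-convex and $m_1\le H^{O(1)}=e^{O(k)}$. Therefore
\[
m_k/m_{k-1}\ge(m_k/m_1)^{1/(k-1)}\ge0.89^{2s}.
\]
Both $m_k$ and $m_{k-1}$ are at least $H^{-O(k)}$. So for $j=k-1,k$ the logarithm in \eqref{jensen} is $O(k\log H)=\lambda^{O(1)}$. The columns of $\widetilde M^k$ and $\widetilde M^{k-1}$ vanish at inactive vertices. Applying \eqref{key} to them and summing, we find
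\[
m_k=\E_L\bigl(\widetilde M^k,\widetilde M\,\widetilde M^{k-1}\bigr)\lesssim0.86^s\sqrt{m_km_{k-1}}.
\]
This contradicts the previous display, because $s\sim\lambda^3$. Proposition \ref{PM} follows.

\section{The sums with a large determinant}\label{sdet}

It remains to prove \eqref{free}. Here we need \eqref{bal} and the characters of infinite order. Fix $I\ne\emptyset$ and put
\[
f_2=f_0*\bar\nu,\qquad f_1=f_2*d_Y,\qquad g_1=g*\nu*\nu_I*\bar\nu_I.
\]
Up to factors $e^{O(\lambda)}$, these functions are supported on norms $\sqrt N$, $\sqrt NY$ and $\sqrt Ny^{2|I|}/Y$. By \eqref{unfold} and Cauchy's inequality in $(\Lambda,v)$,
\[
|S_I|^2\ll U^3\frac{\sqrt Ny^{2|I|}}Y\,\Sigma,\qquad
\Sigma=\int_\CC\sum_{u,u'}\bar f_1([u])\bar f_1([u'])\mathcal K(u,u')\dx\Lambda,
\]
where
\[
\mathcal K(u,u')=\E_{h,h'}\sum_{\la u,v\ra=h,\ \la u',v\ra=h'}\W_0(u,v)\W_0(u',v).
\]
It suffices to show that
\begin{equation}\label{Sigma}
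\Sigma\ll U^{O(1)}\sqrt NY/T.
\end{equation}

\subsection{The kernel}
Put $j=\la u,u'\ra$, so that $j\lesssim Y$. A rational prime dividing $[u]$ or $[u']$ exceeds $z_0^{1/2}$, so it divides neither $hh'$ nor a non-zero $j$. Thus $u,u'$ are primitive whenever $j\ne0$ or $\mathcal K\ne0$. The pairs $(\Lambda,u)$ have measure $\lesssim\sqrt NY$, and given $u$ and $j$ there are $\lesssim1$ choices of $u'$.

If $j=0$, then $u=u'$ and $\mathcal K\lesssim(y/P)^{|I|}/Y\le U/Y$. These terms are acceptable.

If $j\ne0$, then $v=(hu'-h'u)/j$. We have $u'\equiv bu\pmod{j\Lambda}$ for a unit $b$ modulo $j$, and $v\in\Lambda$ if and only if $h'\equiv bh\pmod j$. Put
\[
\fa=\overline{[u]},\quad\fa'=\overline{[u']},\quad a=|\fa|,\quad a'=|\fa'|,\quad
\xi=m+j\sqrt N,\quad m=m(u,u').
\]
By \eqref{xi}, $\xi$ is a totally positive generator of $\fa\overline{\fa'}$, and $m\equiv ab\pmod j$.

Detect the congruence by Dirichlet characters, and apply \eqref{pnt} with partial summation to one prime factor of $h'$. Only the principal character and, if $d_K\mid j$, the character $\chi_K$ give main terms. In the latter case $\chi_K(a)=1$. So, with an error $O(y^{-\delta/2})$ in $\mathcal K$, we may replace the congruence by the factor
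\[
\frac{1+\one[d_K\mid j]\chi_K(m)}{\varphi(|j|)}.
\]

Write $\tau=\log(\xi/\bar\xi)$, so that $m=\sqrt{aa'}\cosh(\tau/2)$ and $j\sqrt N=\sqrt{aa'}\sinh(\tau/2)$. Up to acceptable errors,
\[
\Sigma=\E_{h,h'}\sum_{\fa,\fa'}f_1(\fa)f_1(\fa')
\sum_{\substack{\xi\OO=\fa\overline{\fa'}\\ \xi,\bar\xi>0,\ j\ne0}}
\frac{1+\one[d_K\mid j]\chi_K(m)}{\varphi(|j|)}\,V_{h,h'},
\]
where
\[
V_{h,h'}=W\Bigl(\frac{hm-h'a}{jh\sqrt N}\Bigr)W\Bigl(\frac{ha'-h'm}{jh'\sqrt N}\Bigr)\int G(t)G(t+\tau/2)\dx t.
\]

If $V_{h,h'}\ne0$, then $h'/h$ lies between $\xi/a$ and $\bar\xi/a$. This has probability $\ll\lambda^{14}|\tau|+1/P\lesssim|j|/Y$. Hence the terms with $|\tau|\le2/T$ satisfy \eqref{Sigma}, and we remove them by a smooth cutoff.

Next write $1/\varphi(|j|)=|j|^{-1}\sum_{e\mid j}\mu^2(e)/\varphi(e)$. Discard the terms with $e>T$, and also the term containing $\chi_K$ if $d_K>T$. Summing trivially over $j$ shows that these errors satisfy \eqref{Sigma} too.

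For fixed $h,h'$ we are left with $T^{O(1)}$ sums $\Sigma'/Y$, where
\[
\Sigma'=\sum_{\fa,\fa'}f_1(\fa)f_1(\fa')
\sum_{\substack{\xi\OO=\fa\overline{\fa'},\ \xi,\bar\xi>0\\ \xi\equiv\xi_0\ (q\OO)}}V(\log a,\log a',\tau).
\]
Here $q\le T^2$. The function $V$ is smooth, is supported in a box with sides $O(\lambda)$, and has derivatives of each fixed order bounded by $T^{O(1)}$. All the ideals are prime to $q$, since $Y>T^2$.

\subsection{Hecke characters}
Take the product of $\R$ with the group of fractional ideals prime to $2Nq$. Let $\Gamma$ be its quotient by the elements $(\xi\OO,\log(\xi/\bar\xi))$ with $\xi$ totally positive, prime to $2N$ and congruent to $1$ modulo $q\OO$. This is a compact group with $|\Gamma|\gg|\CC|$. Its characters are Hecke characters $\psi$ of modulus at most $N$, each with a parameter $\tau_\psi$ as in the introduction.

Put $\tilde\psi(\fa)=\psi(\bar\fa)$ and $f(\psi,t)=\sum f(\fa)\psi(\fa)|\fa|^{it}$. Fourier inversion on $\Gamma\times\R^2$ gives
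\begin{equation}\label{four}
\Sigma'\ll\frac{T^{O(1)}}{|\Gamma|}\sum_\psi\iint
\frac{|f_1(\psi,t)f_1(\tilde\psi,t')|}{(1+|t|+|t'|+|\tau_\psi|)^{10}}\dx t\dx t'.
\end{equation}

For $Q\ge1$ we have the mean value estimate
\begin{equation}\label{mv}
\frac1{|\Gamma|}\sum_{|\tau_\psi|\le Q}|f_2(\psi,t)|^2\lesssim QU\sqrt N.
\end{equation}
Indeed, majorise by a Fej\'er kernel and expand the square. The left side is then at most $O(Q)$ times the sum of $(|f_2|*|\bar f_2|)(\xi)\le U$ over the $\xi\in\OO$ with $\xi,\bar\xi\lesssim\sqrt N$. There are $\lesssim\sqrt N$ such $\xi$.

By \eqref{bal}, $f_1(1,t)\lesssim|t|\sqrt N$. So the trivial character contributes $T^{O(1)}\sqrt N$ to \eqref{four}. For the other characters, \eqref{pnt} gives
\[
|f_1(\psi,t)|=|d_Y(\psi,t)|\,|f_2(\psi,t)|\lesssim Y^{1-\delta}|f_2(\psi,t)|
\qquad(|t|,|\tau_\psi|\le N).
\]
Beyond this range we use $|d_Y(\psi,t)|\ll Y$ and the decay in \eqref{four}. Cauchy's inequality and \eqref{mv} now give $\Sigma'\ll T^{O(1)}\sqrt NY^{2-2\delta}$. Since $Y^\delta$ exceeds every fixed power of $T$, this proves \eqref{Sigma}, and hence \eqref{free}.

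\begin{thebibliography}{99}

\bibitem{Ba} W.~D. Banks, \emph{The Alp\"oge--Claude proof of the Riemann hypothesis}, arXiv:2612.09198.

\bibitem{BTZ} F.~Brumley, J.~Thorner and A.~Zaman, \emph{Zeros of Rankin--Selberg $L$-functions at the edge of the critical strip}, J. Eur. Math. Soc. \textbf{24} (2022).

\bibitem{BPP} R.~Br\"unner, A.~Perelli and J.~Pintz, \emph{The exceptional set for the sum of a prime and a square}, Acta Math. Hungar. \textbf{53} (1989).

\bibitem{CU} L.~Clozel and E.~Ullmo, \emph{\'Equidistribution de mesures alg\'ebriques}, Compos. Math. \textbf{141} (2005).

\bibitem{DH} H.~Davenport and H.~Heilbronn, \emph{Note on a result in the additive theory of numbers}, Proc. London Math. Soc. \textbf{43} (1937).

\bibitem{Du} W.~Duke, \emph{Hyperbolic distribution problems and half-integral weight Maass forms}, Invent. Math. \textbf{92} (1988).

\bibitem{DFI1} W.~Duke, J.~Friedlander and H.~Iwaniec, \emph{Equidistribution of roots of a quadratic congruence to prime moduli}, Ann. of Math. \textbf{141} (1995).

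\bibitem{DFI2} W.~Duke, J.~Friedlander and H.~Iwaniec, \emph{Weyl sums for quadratic roots}, Int. Math. Res. Not. (2012).

\bibitem{ELMV} M.~Einsiedler, E.~Lindenstrauss, Ph.~Michel and A.~Venkatesh, \emph{Distribution of periodic torus orbits and Duke's theorem for cubic fields}, Ann. of Math. \textbf{173} (2011).

\bibitem{FI} \'E.~Fouvry and H.~Iwaniec, \emph{Gaussian primes}, Acta Arith. \textbf{79} (1997).

\bibitem{GM} L.~Grimmelt and J.~Merikoski, \emph{On the greatest prime factor and uniform equidistribution of quadratic polynomials}, preprint (2025).

\bibitem{GMPP} L.~Grimmelt, J.~Merikoski, M.~Pandey and A.~Pascadi, \emph{Primes and the M\"obius function over quadratic polynomials}, arXiv:2610.41356.

\bibitem{HL} G.~H. Hardy and J.~E. Littlewood, \emph{Some problems of `Partitio Numerorum'; III}, Acta Math. \textbf{44} (1923).

\bibitem{Ha} G.~Harman, \emph{Prime-Detecting Sieves}, Princeton University Press, 2007.

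\bibitem{HR} H.~A. Helfgott and M.~Radziwi\l\l, \emph{Expansion, divisibility and parity}, arXiv:2103.06853.

\bibitem{Hu} S.~D. Hughes, \emph{Two-point Chowla and multiplicative functions at shifted primes}, arXiv:2612.15815.

\bibitem{HT} P.~Humphries and J.~Thorner, \emph{Zeros of Rankin--Selberg $L$-functions in families}, arXiv:2103.05634.

\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem{LZ} A.~Languasco and A.~Zaccagnini, \emph{A Ces\`aro average of Hardy--Littlewood numbers}, J. Math. Anal. Appl. \textbf{401} (2013).

\bibitem{Liu} B.~Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem{MV} Ph.~Michel and A.~Venkatesh, \emph{The subconvexity problem for $GL_2$}, Publ. Math. IH\'ES \textbf{111} (2010).

\bibitem{Mi} H.~Mikawa, \emph{On the sum of a prime and a square}, Tsukuba J. Math. \textbf{17} (1993).

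\bibitem{OA1} OpenAI, \emph{The Quasi-Riemann Hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint (2026), github.com/openai/math.

\bibitem{OA2} OpenAI, \emph{Weighted dilation graphs, smooth shifted primes and totient fibers}, preprint (2026), github.com/openai/math.

\bibitem{OA3} OpenAI, preprint on the Poisson--Dirichlet law for the prime factors of $p-1$ (2026); reference [25] of \cite{Hu}.

\bibitem{Pi} C.~Pilatte, \emph{Improved bounds for the two-point logarithmic Chowla conjecture}, arXiv:2310.19357.

\bibitem{PA} J.~Pintz and I.~Alth\"ofer, \emph{A prime plus a square: a conditional $11/20$ upper bound}, arXiv:2610.21655.

\bibitem{Ta} T.~Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016).

\bibitem{Ve} A.~Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. \textbf{172} (2010).

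\bibitem{Zh} G.~Zhao, \emph{The exceptional set of a prime and a square}, arXiv:2609.24051.

\end{thebibliography}
\end{document}
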